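\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Kos}{\operatorname{Kos}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\PP}{{\mathbb P}}

\title[Partial sums of Serre's formula and Betti numbers]{Partial sums of Serre's intersection formula and the Buchsbaum--Eisenbud--Horrocks conjecture}
\author{Claude}
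\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Over a singular local ring, the alternating sum of lengths of $\Tor$ modules in Serre's intersection formula~\cite{serre} may diverge. Erman~\cite{erman15} gives it a value in the graded case, using a Hilbert series identity from Avramov and Buchweitz's work on lower bounds for Betti numbers~\cite{ab}. The problem behind that work is a conjecture of Buchsbaum--Eisenbud~\cite{be} and Horrocks~\cite[Problem~24]{hartshorne}. It predicts that a nonzero finitely generated module $M$ of finite projective dimension over a Noetherian local ring satisfies
\begin{equation}\label{eqn:beh}\tag{*}
\beta_i(M)\geq \binom{c}{i}\quad\text{for all } i,
\end{equation}
where $\beta_i(M)$ is the $i$th Betti number and the codimension $c$ is the height of the annihilator of $M$. This is elementary for $c\leq 4$. To our knowledge it has been open for $c=5$, even for $M=R/I$ with $I$ a homogeneous ideal in a polynomial ring. It has also been open for almost complete intersections, that is, ideals of height $c$ with $c+1$ generators, a case studied by Dugger~\cite{dugger}.

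We prove the conjecture for all ideals of height five and for almost complete intersections of every height. No grading is needed, the ring may be singular, and the characteristic is arbitrary.

The conjecture was known for multigraded modules~\cite{charalambous,santoni}, for licci ideals~\cite{hu}, for modules killed by the square of the maximal ideal~\cite{chang}, and for graded modules of small regularity~\cite{erman10}. The bound $\sum_i\beta_i\geq 2^c$ on the sum was proved in dimension five in~\cite{ab}, and in great generality by Walker~\cite{walker} and VandeBogert--Walker~\cite{vw}. For a single Betti number, the general bounds come from the syzygy theorem~\cite{eg}, which for $c=5$ gives $\beta_2,\beta_3\geq 7$ in place of $10$. See~\cite{bg} for a survey and~\cite{bl} for recent work on a variant.

\bigskip

Here is an example of how Serre's formula enters. Let $R$ be regular of dimension five, and suppose that $M=R/I$ has finite length $\ell$ and Betti numbers
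\[
1,\ 6,\ 9,\ 10,\ 8,\ 2.
\]
These satisfy the inequalities of~\cite{eg} and~\cite{walker}. The Koszul complex $C$ on the six generators of $I$ has two homology modules, $M$ and $H$, both of length $\ell$. The differentials of $C\otimes M$ vanish, so
\[
\ell(H_2(C\otimes M))-\ell(H_1(C\otimes M))+\ell(H_0(C\otimes M))=(15-6+1)\ell=10\ell.
\]
This number is bounded above by the sum of two truncations of Serre's formula, namely
\begin{align*}
\ell(\Tor_2(M,M))-\ell(\Tor_1(M,M))+\ell(\Tor_0(M,M))&\leq (9-6+1)\ell,\\
\ell(\Tor_1(M,H))-\ell(\Tor_0(M,H))&\leq (6-1)\ell.
\end{align*}
So $10\ell\leq 9\ell$, and there is no such ideal. The full alternating sums are all zero here, and the information is in the partial sums.

\bigskip

Our main result is the following.

\begin{thm}\label{thm:main}
Let $R$ be a Noetherian local ring, and let $I$ be a proper ideal of height $c$ and finite projective dimension. Suppose that
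\begin{enumerate}
\item $c\leq 5$, or
\item $I$ can be generated by $c+1$ elements.
\end{enumerate}
Then $\beta_i(R/I)\geq\binom{c}{i}$ for all $i$.
\end{thm}

Partial sums make sense whether or not Serre's series converges. Accordingly, part (2) comes from an inequality with no hypothesis on projective dimension.

\begin{thm}\label{thm:square}
Let $R$ be a Cohen--Macaulay local ring of dimension $d$, and let $A$ be its quotient by a system of parameters. Let $M$ be a finitely generated $A$-module, and let $L\neq 0$ be the cokernel of a square matrix over $A$. Then the Betti numbers of $M$ over $R$ satisfy
\[
\beta_i(M)\geq \binom{d}{i}\cdot\frac{\ell(M\otimes L)}{\ell(L)}\quad\text{for all } i.
\]
\end{thm}

Part (1) needs a second idea, since the ideal may have any number of generators. The third syzygy of $R/I$ defines a vector bundle $\cE$ on the punctured spectrum. From the Koszul relations on three elements of $I$ we build a cohomology class, and a theorem of Huneke and Itoh on integral closures shows that it is nonzero. This forces $H^3(\bigwedge^3\cE)\neq 0$, which is impossible if $\cE$ has rank at most four.

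That argument is special to cyclic modules. For arbitrary modules of codimension five we return to partial sums, and we fall one short of~\eqref{eqn:beh}.

\begin{thm}\label{thm:modules}
Let $R$ be a regular local ring in which $2$ is a unit, and let $M$ be a finitely generated module of codimension five. Then $\beta_2(M)\geq 9$ and $\beta_3(M)\geq 9$.
\end{thm}

\bigskip

We collect the facts we need about partial sums, integral closures and syzygies in \S\ref{sec:background}, and we prove the three theorems in \S\ref{sec:proof}. In \S\ref{sec:examples} we give examples, identify the sources of our techniques, and describe what remains open.

\section{Background}\label{sec:background}

Throughout, $(R,\fm)$ is a Noetherian local ring and $\ell$ denotes length. For a finitely generated module $M$ we write $F$ for the minimal free resolution, with differentials $\varphi_i\colon F_i\to F_{i-1}$. We set $r_0=0$ and
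\[
r_{i+1}=r_{i+1}(M):=\beta_i-\beta_{i-1}+\dots+(-1)^i\beta_0,
\]
so that $\beta_i=r_i+r_{i+1}$. For a complex $C$ in nonnegative homological degrees whose homology modules have finite length, we set
\[
\sigma_i(C):=\sum_{j\leq i}(-1)^{i-j}\ell(H_j(C)).
\]
If $N$ has finite length, then $\sigma_i(M,N):=\sigma_i(F\otimes N)$ is $(-1)^i$ times the $i$th partial sum of Serre's series for $M$ and $N$. The first lemma is the algebraic form of the strong Morse inequalities.

\begin{lemma}\label{lem:morse}
\begin{enumerate}
\item If $0\to C'\to C\to C''\to 0$ is an exact sequence of such complexes, then $\sigma_i(C)\leq\sigma_i(C')+\sigma_i(C'')$.
\item If $N$ has finite length, then $\sigma_i(M,N)\leq r_{i+1}(M)\,\ell(N)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), the long exact sequence shows that $\sigma_i(C')+\sigma_i(C'')-\sigma_i(C)$ is the length of the kernel of $H_i(C')\to H_i(C)$. For (2), the truncation $F_{\leq i}\otimes N$ has $\sigma_i=r_{i+1}\ell(N)$, because its Euler characteristic can be computed from its terms. Its homology is $\Tor_j(M,N)$ in each degree $j<i$, and in degree $i$ its homology surjects onto $\Tor_i(M,N)$.
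\end{proof}

We will use the following standard reduction. Let $\fp$ be a minimal prime of $M$ whose height is the codimension $c$ of $M$. Then $M_\fp$ is a nonzero module of finite length over a ring of dimension $c$, and $\beta_i(M_\fp)\leq\beta_i(M)$. If $M$ has finite projective dimension, then $R_\fp$ is Cohen--Macaulay by the intersection theorem~\cite{roberts}. We can also make the residue field infinite by passing from $R$ to $R[t]_{\fm R[t]}$, which preserves dimension, depth, lengths and Betti numbers.

We write $\overline Q$ for the integral closure of an ideal $Q$.

\begin{lemma}\label{lem:itoh}
Let $R$ be Cohen--Macaulay of dimension $d\geq 1$ with infinite residue field, and let $I$ be $\fm$-primary. There is a parameter ideal $Q=(x_1,\dots,x_d)$ with $Q\subseteq I\subseteq\overline Q$, and it has the following properties.
\begin{enumerate}
\item The elements $x_1,\dots,x_d$ are linearly independent in $\overline Q/\fm\overline Q$, and hence in $I/\fm I$.
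\item If $a_1x_1+\dots+a_dx_d\in I^2$, then every $a_i$ lies in $\overline Q$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $Q$ to be a minimal reduction of $I$. It is also a minimal reduction of $\overline Q$, so $Q\cap\fm\overline Q=\fm Q$ by~\cite[\S 8.3]{hs}. This gives (1).

Itoh~\cite[Theorem~1]{itoh} proved that $Q\cap\overline{Q^2}=Q\,\overline Q$ for any ideal $Q$ generated by a regular sequence in a Noetherian ring. (Huneke~\cite{huneke} proved this independently in equal characteristic.) Since $I^2\subseteq\overline{Q^2}$, we can write $\sum a_ix_i=\sum b_ix_i$ with $b_i\in\overline Q$. The $x_i$ form a regular sequence, so $a_i-b_i\in Q$. This gives (2).
\end{proof}

For the rest of this section, $R$ is Cohen--Macaulay of dimension $d\geq 1$, and $M\neq 0$ has finite length and finite projective dimension. Then $F$ has length $d$, and $F^\dagger:=\Hom(F,R)[d]$ is the minimal free resolution of the finite length module $M^\dagger:=\Ext^d(M,R)$. In particular $\beta_i(M^\dagger)=\beta_{d-i}(M)$.

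\begin{lemma}\label{lem:br}
We have $r_2\geq d-1$. If $r_2=d-1$ and $d\geq 2$, then $\beta_2\geq\binom d2$. Moreover, $\beta_i\geq\binom di$ holds for $i\in\{0,1,d-1,d\}$, and it holds for all $i$ if $d\leq 4$.
\end{lemma}
\begin{proof}
The maximal minors of $\varphi_1$ generate an ideal of height $d$, and such an ideal has height at most $\beta_1-\beta_0+1=r_2+1$. If equality holds, then the Buchsbaum--Rim complex of $\varphi_1$ resolves $M$; see~\cite[Theorem~A2.10]{eisenbud}. This complex is minimal, so for $d\geq 2$ we get
\[
\beta_2=\binom{\beta_1}{\beta_0+1}=\binom{\beta_0+d-1}{d-2}\geq\binom d2.
\]
Applying $r_2\geq d-1$ to $M$ and to $M^\dagger$ gives $\beta_1,\beta_{d-1}\geq d$. When $d=4$ it also gives $\beta_2=(\beta_1-\beta_0)+(\beta_3-\beta_4)\geq 6$.
\end{proof}

Now let $d=5$, and let $U=\Spec R\setminus\{\fm\}$. All sheaf cohomology is taken on $U$, and we use the same letter for a free module and its sheaf. Since $R$ is Cohen--Macaulay, $H^0(\cO)=R$ and $H^j(\cO)=0$ for $j\neq 0,4$. The complex $F$ is exact on $U$, so there are exact sequences of vector bundles
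\begin{equation}\label{eqn:KE}
0\to\cK\to F_1\to F_0\to 0,\qquad 0\to\cE\to F_2\to\cK\to 0,
\end{equation}
where $\cK$ has rank $r_2$ and $\cE$ has rank $r_3$. The bundle $\cE$ is also the image of $\varphi_3$. Hence replacing $M$ by $M^\dagger$ replaces $\cE$ by $\cE^*$, and $r_3(M^\dagger)=r_3(M)$.

\begin{lemma}\label{lem:five}
Suppose that $d=5$.
\begin{enumerate}
\item The connecting map $F_0\to H^1(\cK)$ induces an isomorphism $M\cong H^1(\cK)$.
\item If $j\geq r_3-1$, then $H^3(\bigwedge^j\cE)=0$.
\item Both $\beta_2$ and $\beta_3$ are at least $\min\{10,\,r_3+5\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first sequence in~\eqref{eqn:KE} gives (1) and shows that $H^2(\cK)=0$. The second then gives $H^3(\cE)=0$, and the same argument for $M^\dagger$ gives $H^3(\cE^*)=0$. By~\eqref{eqn:KE} the determinant of $\cE$ is trivial. So for $j\geq r_3-1$ the bundle $\bigwedge^j\cE$ is isomorphic to $\cE^*$, $\cO$ or $0$, which proves (2).

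By Lemma~\ref{lem:br}, either $\beta_2\geq 10$, or else $r_2\geq 5$ and $\beta_2=r_2+r_3\geq r_3+5$. Applying this to $M^\dagger$ gives the bound on $\beta_3$.
\end{proof}

\section{Proofs of Main Results}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:square}]
Let $A=R/(x_1,\dots,x_d)$, and let $L$ be the cokernel of $g\colon A^m\to A^m$. Lift $g$ to a complex $P=(R^m\to R^m)$ in degrees $1$ and $0$, and let $C=\Kos(x_1,\dots,x_d)\otimes P$. We estimate $\sigma_i(F\otimes C)$ in two ways.

First, $F\otimes C$ is quasi-isomorphic to $M\otimes C$. The $x_j$ annihilate $M$, so
\[
M\otimes C\cong\bigoplus_{j=0}^d\,(M\otimes P)[j]^{\oplus\binom dj}.
\]
The two terms of $M\otimes P$ have equal length, so its two homology modules both have length $\ell(M\otimes L)$. Thus $\sigma_n(M\otimes P)$ equals $\ell(M\otimes L)$ for $n=0$, and it vanishes for all other $n$. It follows that
\begin{equation}\label{eqn:lower}
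\sigma_i(F\otimes C)=\binom di\,\ell(M\otimes L).
\end{equation}

Second, the $x_j$ form a regular sequence, so $C$ is quasi-isomorphic to $A\otimes P$. Let $L'=\ker g$, which has the same length as $L$. Then $L'[1]$ is a subcomplex of $A\otimes P$, and the quotient is quasi-isomorphic to $L$. Tensoring with $F$ and applying both parts of Lemma~\ref{lem:morse}, we obtain
\[
\sigma_i(F\otimes C)\leq\sigma_i(M,L)+\sigma_{i-1}(M,L')\leq(r_{i+1}+r_i)\,\ell(L)=\beta_i(M)\,\ell(L).
\]
Together with~\eqref{eqn:lower}, this proves the theorem.
\end{proof}

The case of height five rests on the next proposition.

\begin{prop}\label{prop:cyclic}
Let $R$ be Cohen--Macaulay of dimension five with infinite residue field, and let $M=R/I\neq 0$ have finite length and finite projective dimension. Then $H^3(\bigwedge^3\cE)\neq 0$. Consequently $r_3\geq 5$.
\end{prop}
\begin{proof}
The second assertion follows from the first and Lemma~\ref{lem:five}(2). Suppose that $H^3(\bigwedge^3\cE)=0$.

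We have $F_0=R$. Choose $Q=(x_1,\dots,x_5)$ as in Lemma~\ref{lem:itoh}, and choose $e_i\in F_1$ with $\varphi_1(e_i)=x_i$. By Lemma~\ref{lem:itoh}(1), the $e_i$ are part of a basis of $F_1$. The Koszul relations $z_{ij}:=x_ie_j-x_je_i$ lie in $\ker\varphi_1$, so we may write
\[
z_{ij}=\varphi_2(\kappa_{ij})\quad\text{with }\kappa_{ij}\in F_2.
\]

\smallskip
{\bf Step 1: an exact sequence.}
The surjection $F_2\to\cK$ defines a Koszul complex $\bigwedge^\bullet F_2\otimes S^\bullet\cK$, where $S^\bullet$ is the symmetric algebra. Its strand of degree three gives a sequence
\[
0\to{\textstyle\bigwedge^3}\cE\to{\textstyle\bigwedge^3}F_2\to{\textstyle\bigwedge^2}F_2\otimes\cK\to F_2\otimes S^2\cK\to S^3\cK\to 0.
\]
This is exact in every characteristic, because locally $F_2\cong\cE\oplus\cK$. Let $\mathcal A=\bigwedge^3F_2/\bigwedge^3\cE$, and let $\mathcal B$ be the kernel of $F_2\otimes S^2\cK\to S^3\cK$. Since $H^2(\cO)=0$ and $H^3(\bigwedge^3\cE)=0$, we have $H^2(\mathcal A)=0$. Therefore $\bigwedge^2F_2\otimes H^1(\cK)$ surjects onto $H^1(\mathcal B)$, and the sequence
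\begin{equation}\label{eqn:exact}
{\textstyle\bigwedge^2}F_2\otimes H^1(\cK)\longrightarrow F_2\otimes H^1(S^2\cK)\longrightarrow H^1(S^3\cK)
\end{equation}
is exact.

\smallskip
{\bf Step 2: a cycle.}
We compute \v{C}ech cohomology with the affine cover $U_\alpha=\Spec R[x_\alpha^{-1}]$ of $U$, and we view $S^j\cK$ as a subbundle of $S^jF_1$. On $U_\alpha$, the section $u_\alpha:=e_\alpha/x_\alpha$ satisfies $\varphi_1(u_\alpha)=1$. By Lemma~\ref{lem:five}(1), the class $\xi$ of the cocycle $(u_{\alpha'}-u_\alpha)$ generates $H^1(\cK)$.

For $e\in F_1$, define a section of $S^2F_1$ over $U_\alpha$ by
\[
w_\alpha(e):=2e\,u_\alpha-\varphi_1(e)\,u_\alpha^2.
\]
On an overlap we have
\[
w_{\alpha'}(e)-w_\alpha(e)=(u_{\alpha'}-u_\alpha)\cdot\bigl(2e-\varphi_1(e)u_\alpha-\varphi_1(e)u_{\alpha'}\bigr),
\]
and both factors are sections of $\cK$. These differences therefore define a class $\theta(e)\in H^1(S^2\cK)$, which is $R$-linear in $e$. Set
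\[
\gamma:=\kappa_{23}\otimes\theta(e_1)+\kappa_{31}\otimes\theta(e_2)+\kappa_{12}\otimes\theta(e_3)\in F_2\otimes H^1(S^2\cK).
\]
In the symmetric algebra of $F_1$ we have the identities
\[
z_{23}e_1+z_{31}e_2+z_{12}e_3=0,\qquad x_1z_{23}+x_2z_{31}+x_3z_{12}=0.
\]
They give $z_{23}w_\alpha(e_1)+z_{31}w_\alpha(e_2)+z_{12}w_\alpha(e_3)=0$ for every $\alpha$. Hence $\gamma$ maps to zero in $H^1(S^3\cK)$, and so it lies in the image of the first map of~\eqref{eqn:exact}.

\smallskip
{\bf Step 3: a containment in $I^2$.}
Up to sign, that first map sends $(a\wedge b)\otimes\xi$ to $a\otimes\varphi_2(b)\xi-b\otimes\varphi_2(a)\xi$. Let $\lambda\colon F_2\to R$ be any linear form, and put
\[
e:=\lambda(\kappa_{23})e_1+\lambda(\kappa_{31})e_2+\lambda(\kappa_{12})e_3.
\]
Applying $\lambda\otimes 1$ to $\gamma$, we find that $\theta(e)=z\,\xi$ for some $z\in\ker\varphi_1$. This means that there are sections $y_\alpha$ of $S^2\cK$ over $U_\alpha$ such that the sections
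\[
w_\alpha(e)-z\,u_\alpha-y_\alpha
\]
agree on overlaps. Since $H^0(\cO)=R$, they are the restrictions of one element $w$ of the free $R$-module $S^2F_1$.

Now apply $S^2\varphi_1\colon S^2F_1\to R$, whose image is $I^2$. This map kills $z\,u_\alpha$ and $y_\alpha$, and it sends $w_\alpha(e)$ to $2\varphi_1(e)-\varphi_1(e)=\varphi_1(e)$. So it sends $w$ to $\varphi_1(e)$, and we conclude that
\begin{equation}\label{eqn:square}
\lambda(\kappa_{23})x_1+\lambda(\kappa_{31})x_2+\lambda(\kappa_{12})x_3\in I^2.
\end{equation}

\smallskip
{\bf Step 4: the contradiction.}
By~\eqref{eqn:square} and Lemma~\ref{lem:itoh}(2), we have $\lambda(\kappa_{23})\in\overline Q$. As $\lambda$ was arbitrary, $\kappa_{23}\in\overline QF_2$. The resolution $F$ is minimal, so
\[
x_2e_3-x_3e_2=\varphi_2(\kappa_{23})\in\fm\overline QF_1.
\]
Since $e_2$ and $e_3$ are part of a basis, $x_2\in\fm\overline Q$. This contradicts Lemma~\ref{lem:itoh}(1).
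\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
There is nothing to prove if $c=0$. By the reduction in \S\ref{sec:background}, we may assume that $R$ is Cohen--Macaulay of dimension $c\geq 1$ with infinite residue field, and that $I$ is $\fm$-primary.

\smallskip
{\bf Height at most five:}
Lemma~\ref{lem:br} covers everything except $\beta_2$ and $\beta_3$ when $c=5$. In that case $r_3\geq 5$ by Proposition~\ref{prop:cyclic}, and so $\beta_2,\beta_3\geq 10$ by Lemma~\ref{lem:five}(3).

\smallskip
{\bf Almost complete intersections:}
By Lemma~\ref{lem:itoh}(1), we can write $I=(x_1,\dots,x_c,g)$, where $x_1,\dots,x_c$ is a system of parameters. Over $A=R/(x_1,\dots,x_c)$, the module $R/I$ is the cokernel of the $1\times 1$ matrix $(g)$. We apply Theorem~\ref{thm:square} with $M=L=R/I$, noting that $M\otimes L\cong L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:modules}]
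After localizing, we may assume that $\dim R=5$ and that $M\neq 0$ has finite length. By Lemma~\ref{lem:five}(3), it is enough to show that $r_3\geq 4$. Suppose that $r_3\leq 3$. Then $H^3(\bigwedge^2\cE)=0$ by Lemma~\ref{lem:five}(2).

Since $2$ is a unit, $F\otimes F$ is the direct sum of the eigencomplexes $S^2F$ and $\Lambda^2F$ of the involution $a\otimes b\mapsto(-1)^{|a||b|}b\otimes a$, for the eigenvalues $1$ and $-1$. Their homology modules are summands of the modules $\Tor_j(M,M)$, so they vanish for $j>5$. We claim that
\begin{equation}\label{eqn:vanish}
H_1(\Lambda^2F)=0\quad\text{and}\quad H_4(S^2F)=0.
\end{equation}

Let $G=F_{\leq 2}$. The complexes $\Lambda^2G$ and $\Lambda^2F$ agree in degrees at most two, so they have the same $H_1$. On $U$, the complex $G$ is quasi-isomorphic to $\cE[2]$, and hence $\Lambda^2G$ is quasi-isomorphic to $(\bigwedge^2\cE)[4]$. Now $\Lambda^2G$ consists of free modules in degrees $0,\dots,4$, and $H^j(\cO)=0$ for $j\neq 0,4$. The hypercohomology spectral sequence therefore gives
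\[
H_1(\Lambda^2G)\cong\mathbb H^{-1}(U,\Lambda^2G)\cong H^3({\textstyle\bigwedge^2}\cE)=0.
\]
This is the first half of~\eqref{eqn:vanish}.

The same argument for $M^\dagger$ gives $H_1(\Lambda^2F^\dagger)=0$. An odd shift interchanges $S^2$ and $\Lambda^2$, so $\Lambda^2F^\dagger\cong\Hom(S^2F,R)[10]$. By local duality, a bounded complex $C$ of finite free modules with finite length homology satisfies $\ell(H_j(\Hom(C,R)))=\ell(H_{-j-5}(C))$. Taking $C=S^2F$ and $j=-9$ gives the second half of~\eqref{eqn:vanish}.

Write $\chi$ for the alternating sum of the lengths of homology. The identity
\[
\chi(S^2F)-\chi(\Lambda^2F)=2^{\dim R}\,\ell(M)
\]
holds over any regular local ring in which $2$ is a unit; it comes from the Adams operations of Gillet and Soul\'e~\cite{gs}, in the form used in~\cite{walker}. Also $\chi(S^2F)+\chi(\Lambda^2F)=\chi(F\otimes M)=0$, because $\sum(-1)^i\beta_i=0$. Thus $\chi(S^2F)=16\,\ell(M)$.

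By~\eqref{eqn:vanish}, we have $\chi(S^2F)\leq\sigma_2(S^2F)$ and $\sigma_2(\Lambda^2F)\geq 0$. Lemma~\ref{lem:morse}(2) now gives
\[
16\,\ell(M)\leq\sigma_2(S^2F)+\sigma_2(\Lambda^2F)=\sigma_2(M,M)\leq r_3\,\ell(M)\leq 3\,\ell(M),
\]
which is absurd.
\end{proof}

\section{Examples and remarks}\label{sec:examples}

\begin{example}[Many generators]
The sequence $1,9,12,9,7,2$ has $(r_1,\dots,r_5)=(1,8,4,5,2)$ and sum $40$. It satisfies the inequalities of~\cite{eg} and~\cite{walker}, and the computation in the introduction does not apply to it. By Theorem~\ref{thm:main}(1), it is not the Betti sequence of $R/I$ for any ideal of height five in any local ring.
\end{example}

\begin{example}[A divergent series]
Let $R$ be the local ring at the vertex of the cone over a smooth plane cubic, the opening example of~\cite{erman15}, and let $k$ be its residue field. Serre's series for the pair $(k,k)$ is
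\[
1-3+4-4+4-\cdots,
\]
and the numbers $\sigma_i(k,k)$ are $1,2,2,2,\dots$. The ideal $\fm$ has height two and three generators, and Theorem~\ref{thm:square} applies to it although the series diverges. More generally, the proof of Theorem~\ref{thm:main}(2) shows that~\eqref{eqn:beh} holds for $R/I$ whenever $I$ is an almost complete intersection in a Cohen--Macaulay local ring, whatever its projective dimension.
\end{example}

\begin{example}[The Koszul complex]
Let $R$ be regular of dimension five, and let $I=\fm$. Then $r_3=6$ and~\eqref{eqn:beh} is an equality. The elements $\kappa_{ij}$ with $i<j$ form a basis of $F_2$, and for the coordinate $\lambda$ dual to $\kappa_{23}$ the containment~\eqref{eqn:square} would read $x_1\in\fm^2$. For a general ideal, the Koszul relations need not be minimal syzygies. Lemma~\ref{lem:itoh}(2) is what replaces minimality.
\end{example}

\begin{remark}\label{rmk}
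We end with some comments on the methods and their limits.
\begin{enumerate}
\item Bounding Betti numbers by tensoring $F$ with a finite length module and comparing lengths is the strategy of Walker~\cite{walker}, as is the use of $S^2F$ and $\Lambda^2F$. He adds the resulting inequalities over all homological degrees, and we use partial sums in order to isolate one degree. Cohomology of exterior powers has also been used before to bound ranks of vector bundles, for instance by Mohan Kumar, Peterson and Rao~\cite{kpr}.

\item We have not proved~\eqref{eqn:beh} for all modules of codimension five. Over a regular local ring of dimension five in which $2$ is a unit, the proofs above leave one numerical possibility for a counterexample of finite length. After possibly replacing $M$ by $M^\dagger$, it would have
\[
\beta_1=\beta_0+5\quad\text{and}\quad\beta_2=9,
\]
and neither $M$ nor $M^\dagger$ would be cyclic. There is also a stronger form of the conjecture, which asks that $r_i\geq\binom{d-1}{i-1}$ for modules of finite length. For $d=5$ it predicts $r_3\geq 6$, one more than Proposition~\ref{prop:cyclic} provides.

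\item For an $\fm$-primary ideal $I$ with $d+2$ generators in a Gorenstein local ring of dimension $d$, the Koszul homology modules have lengths $\ell,2\ell,\ell$, where $\ell=\ell(R/I)$. The argument of the introduction gives $\binom{d+1}{i}\leq r_{i+1}+2r_i+r_{i-1}$ for $i\geq 1$. In other words,
\[
\beta_i(R/I)+\beta_{i-1}(R/I)\geq\binom di+\binom d{i-1}.
\]
So for these ideals~\eqref{eqn:beh} cannot fail in two consecutive degrees.

\item By Horrocks' correspondence~\cite{horrocks}, a vector bundle on $\PP^4$ with $H^1_*=H^3_*=0$ is the direct sum of line bundles and the third syzygy sheaf of its module $H^2_*$. The proof of Theorem~\ref{thm:modules} thus shows that, in characteristic other than two, such a bundle splits if its rank is at most three. Proposition~\ref{prop:cyclic} shows that, in any characteristic, its rank is at least five if $H^2_*$ is nonzero and cyclic.

\item Other classical questions on Serre's formula were settled recently. Positivity holds over all regular local rings~\cite{openai,lau}, while the Peskine--Szpiro dimension inequality fails for modules of finite projective dimension over singular rings~\cite{ma}. Our proofs use none of this work.
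\end{enumerate}
\end{remark}

\end{document}
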